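# Isolated singularities of the fractional Yamabe equation of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the positive singular solutions of $(-\Delta)^\sigma u=u^{\frac{n+2\sigma}{n-2\sigma}}$ on $\mathbb R^n\setminus\{0\}$ for every $n\ge2$ and every real $\sigma\in(0,n/2)$. Up to dilation they form a single curve of Fowler (Delaunay) solutions, parametrized by a Hamiltonian, and each is nondegenerate. This answers a question of Jin and Xiong. We deduce that local singular solutions converge to a Fowler solution at a power rate, which extends the Caffarelli–Gidas–Spruck theorem to all orders.

## 1. Introduction

Let $n\ge2$ and $0<\sigma<n/2$, and put
$$\alpha=\tfrac n2-\sigma,\qquad \beta=\tfrac n2+\sigma,\qquad p=\beta/\alpha .$$
As in [CLO1, JX], we understand $(-\Delta)^\sigma u=u^p$ in the integral form
$$u(x)=c_{n,\sigma}\int_{\mathbb R^n}\frac{u(y)^p}{|x-y|^{n-2\sigma}}\,dy,\qquad x\ne0, \tag{1.1}$$
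where $c_{n,\sigma}$ is the Riesz constant. Solutions are positive and continuous, hence smooth, away from $0$. A solution is *singular* if it is unbounded near $0$. Singular solutions are radial [CLO1], and $u=|x|^{-\alpha}v(-\log|x|)$ turns (1.1) into
$$v=K*v^p\ \text{ on }\mathbb R,\qquad K(t)=c_{n,\sigma}\int_{S^{n-1}}(2\cosh t-2\theta_1)^{-\alpha}\,d\theta. \tag{1.2}$$
Jin and Xiong [JX, §1] posed the classification of the solutions of (1.2) as an open question.

These solutions are the models for isolated singularities on any background. The sharp dimension thresholds of Han–Jiang–Wang–Xiong–Zhang [HJWXZ] for $\sigma=1$, and of Liao [L] for the boundary Yamabe equation ($\sigma=\frac12$), decide when curved solutions converge to them.

**Previous results.** The classification was known in the following cases.

- For $\sigma=1$ it is classical. The local asymptotics are due to Caffarelli–Gidas–Spruck [CGS]; see also [KMPS].
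- For $\sigma=2$ it is due to Frank–König [FK]. König [K] recently proved classification and nondegeneracy for all integers $\sigma$. See [K] also for the local asymptotics known when $\sigma=2$.
- For $\sigma<1$ close to $1$ it is proved in [ADORW].
- For $\sigma=\frac12$ it is due, with local asymptotics, to Jin–Liao–Xiong [JLX] and Bogo [B]. An extension by Jin–Liao–Xiong to $0<\sigma<1$ is announced in [JLX] and reported in [K].

For non-integer $\sigma>1$, Jin and Xiong [JX] proved sharp bounds and asymptotic symmetry. Following [DPGW], they also constructed periodic solutions of large period.

**New results.** Let $v_c$ be the positive constant solution of (1.2). For any solution, the quantity
$$\mathcal H(v)=\frac{v(t)^{p+1}}{p+1}+\iint_{s<t<s'}K'(s'-s)\,v(s)^pv(s')^p\,ds\,ds' \tag{1.3}$$
is independent of $t$. Put $E_c=\mathcal H(v_c)=(\frac1{p+1}-\frac12)v_c^{p+1}<0$.

**Theorem 1.** *Let $n\ge2$ and $0<\sigma<n/2$.*

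*(a) For each $E\in[E_c,0)$, equation (1.2) has exactly one positive solution $v_E$ with $\mathcal H(v_E)=E$, up to translation. The singular solutions of (1.1) are exactly*
$$u_{E,\tau}(x)=|x|^{-\alpha}v_E(\tau-\log|x|),\qquad E\in[E_c,0),\ \tau\in\mathbb R .$$
*We have $v_{E_c}=v_c$. For $E>E_c$, a suitable translate $v_E$ is even and $T_E$-periodic, satisfies $v_E'<0$ on $(0,T_E/2)$, and is $C^1$ in $E$.*

*(b) For each $E$ there is $\delta>0$ with the following property. The continuous solutions $\varphi$ of the linearization of (1.1) at $u_{E,\tau}$ with $|\varphi|\le C|x|^{-\alpha}(|x|^\delta+|x|^{-\delta})$ are radial and form a two-dimensional space. For $E>E_c$ it is spanned by $\partial_\tau u_{E,\tau}$ and $\partial_Eu_{E,\tau}$.*

**Theorem 2.** *Let $n\ge2$ and $0<\sigma<n/2$. Let $g\in C^1(B_1)$ and $u\in C(B_1\setminus\{0\})\cap L^p(B_1)$ be positive and satisfy*
$$u(x)=c_{n,\sigma}\int_{B_1}\frac{u(y)^p}{|x-y|^{n-2\sigma}}\,dy+g(x). \tag{1.4}$$
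*If $\liminf_{x\to0}|x|^\alpha u(x)>0$, then $u=u_{E,\tau}\,(1+O(|x|^\delta))$ as $x\to0$, for some $E$, $\tau$ and $\delta>0$.*

By (F3) below, when $g$ is $\sigma$-harmonic the lower bound holds at every nonremovable singularity. Every isolated singularity is then either removable or asymptotic to a Fowler solution.

To my knowledge, Theorem 1 is new for every non-integer $\sigma>1$, and Theorem 2 is new for every $\sigma>1$ other than $2$. The proofs cover all orders and use none of the earlier classifications of singular solutions. We do not treat $n=1$, and we do not prove that $T_E$ is monotone.

**Method.** For non-integer $\sigma>1$ there is no ODE and no second-order extension problem. The kernel $K$ is also not variation diminishing, because the reciprocal of its Laplace transform is not entire. We use two arguments.

For $\sigma>2$ we show that a profile is determined by its value and derivative at one point, as in [vdB, FK, K] for ODEs. We count sign changes through the differential factors of the operator, in the tradition of [GK]. The remaining fractional factor could create zeros. The main new estimate (§3) shows that at the critical exponent it does not, because consecutive nodal intervals carry geometrically decreasing weighted mass. In §4 we transfer this from eigenfunctions on a circle to arbitrary solutions on the line, using spectral averaging in the manner of Wegner [W].

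For $\sigma\le2$ we use a Popov-type multiplier inequality (§5). It is a Fourier form of the monotonicity formula of Frank–Lenzmann–Silvestre [FLS], which turns out to persist beyond $\sigma=1$. We then follow the Hamiltonian continuation scheme of [JLX].

**Results used.**

- **(F1)** Singular solutions of (1.1) are radial [CLO1]. Solutions bounded near $0$ are bubbles $c\,(\lambda/(1+\lambda^2|x-x_0|^2))^\alpha$ [CLO2, Li].
- **(F2)** For $\sigma<1$, singular solutions decrease in $|x|$ [CJSX, Theorem 1.3].
- **(F3)** [JX, Theorem 1.3] Solutions of (1.4) satisfy $u\le C|x|^{-\alpha}$ and $u=\bar u(|x|)(1+O(|x|))$ near $0$, where $\bar u$ is the spherical mean. Suppose also that $g$ is smooth and $(-\Delta)^\sigma g=0$ in $B_1$. For non-integer $\sigma$, assume here that $g>0$ on $\mathbb R^n$ and $\int|\nabla^kg|(1+|y|)^{k-n-2\sigma}dy<\infty$ for $0\le k\le2\lfloor\sigma\rfloor$. Then either $u$ is smooth at $0$, or $u\ge c|x|^{-\alpha}$ near $0$.

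## 2. Preliminaries

### 2.1 The operator

The kernel $K$ is even, positive, integrable and decreasing on $(0,\infty)$. From (1.2), $K(t)\asymp-K'(t)\asymp e^{-\alpha t}$ for $t\ge1$, and $|t^jK^{(j)}|\le C(1+|t|)^jK$ for $j=1,2$. The formula for the Riesz potential of a power gives $K*e^{\lambda t}=e^{\lambda t}/P(\lambda)$ for $|\operatorname{Re}\lambda|<\alpha$, where
$$P(\lambda)=2^{2\sigma}\frac{\Gamma(\frac{\beta+\lambda}2)\Gamma(\frac{\beta-\lambda}2)}{\Gamma(\frac{\alpha+\lambda}2)\Gamma(\frac{\alpha-\lambda}2)} .$$
We write $P=P(\partial_t)$. The product formula for $\Gamma$ shows that $\Theta(\xi)=P(i\xi)$ satisfies $\Theta'>0$ on $(0,\infty)$. Define $\omega>0$ by $\Theta(\omega)=p\,\Theta(0)=pv_c^{p-1}$.

Put
$$m=\lceil\sigma\rceil-1,\qquad \mu_i=\alpha+2i,\qquad \nu=\mu_m<\beta,\qquad L_i=\mu_i^2-\partial_t^2 .$$
Thus $L_i^{-1}$ is convolution with $e^{-\mu_i|t|}/(2\mu_i)$, and $L_i$ obeys the maximum principle on bounded intervals. We have
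$$K=L_0^{-1}\cdots L_{m-1}^{-1}q,\qquad q*y=\sum_{i\ge m}r_iL_i^{-1}y,\qquad r_i\ge0,\quad r_m>0. \tag{2.1}$$
Indeed, by Euler's beta integral, $q$ is a positive multiple of $k*k(-\,\cdot)$, where $k(t)=e^{-\nu t}(1-e^{-2t})^{\sigma-m-1}1_{t>0}$. Since $0<\sigma-m\le1$, the binomial series of $k$ has nonnegative coefficients. Note that $q$ is integrable and is $O(e^{-\nu|t|})$ at infinity.

For $0<\gamma<\beta$ let
$$X^s_\gamma=\cosh(\gamma t)H^s(\mathbb R)=e^{\gamma t}H^s+e^{-\gamma t}H^s .$$
The symbol $P$ is holomorphic for $|\operatorname{Re}\lambda|<\beta$. By Stirling's formula it differs from $(\beta^2-\lambda^2)^\sigma$ by $O((1+|\lambda|)^{2\sigma-1})$ on closed substrips. Hence $P:X^{s+2\sigma}_\gamma\to X^s_\gamma$ is bounded, elliptic regularity holds, and
$$\|w\|_{X_\gamma^{s+2\sigma}}\le C\big(\|Pw\|_{X^s_\gamma}+\|w\|_{X_\gamma^{-2}}\big),\qquad s\ge0. \tag{2.2}$$
Lower-order norms of $w$ on the right can be absorbed by interpolation.

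### 2.2 The Hamiltonian

Fix a smooth nondecreasing $\chi$ with $\chi=0$ for $t\le0$ and $\chi=1$ for $t\ge1$. The identity
$$[P,\chi]a=(1-\chi)P(\chi a)-\chi P((1-\chi)a)$$
shows that
$$[P,\chi]:X^{s+2\sigma}_\gamma\to e^{\gamma t}H^s\cap e^{-\gamma t}H^s\quad\text{is bounded.} \tag{2.3}$$
So the forms
$$\Omega(a,b)=\langle[P,\chi]a,b\rangle,\qquad B(a,b)=\Omega(a',b)-\langle\chi'Pa,b\rangle$$
are continuous on $X^{2\sigma}_\gamma\times X^0_\gamma$ and on $X^{1+2\sigma}_\gamma\times X^0_\gamma$, respectively. The form $\Omega$ is antisymmetric. The form $B$ is symmetric, since $B(a,b)=\int\chi\,(a'Pb+b'Pa)$ for decaying functions.

Let $|f|+|f'|\le Ce^{\delta|t|}$ with $\delta<\alpha$, and put $I_f(t)=\iint_{s<t<s'}K'(s'-s)f(s)f(s')\,ds\,ds'$. Then
$$I_f'=-f\,(K*f)',\qquad B(K*f,K*f)=2\int\chi'I_f. \tag{2.4}$$
For the first identity, integrate $I_f'(t)=f(t)\int_0^\infty K'(r)(f(t+r)-f(t-r))\,dr$ by parts. The second follows from the first for compactly supported $f$, and in general by approximation.

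For bounded smooth solutions, it follows that (1.3) is independent of $t$ and equals
$$\widetilde{\mathcal H}(v):=\tfrac12B(v,v)+\int\chi'\frac{v^{p+1}}{p+1}.$$
If $U$ is such a solution, bounded away from zero, Taylor's formula gives
$$\widetilde{\mathcal H}(U+w)-\mathcal H(U)=\Omega(U',w)+\tfrac12B(w,w)+\tfrac12\int\chi'\big(pU^{p-1}+o(1)\big)w^2 \tag{2.5}$$
as $w\to0$ uniformly on $[0,1]$. By the definition of $B$,
$$B(\phi,\psi)+\int\chi'V\phi\psi=\Omega(\phi',\psi)\qquad\text{if }P\phi=V\phi. \tag{2.6}$$

Now let $V$ be smooth and $T$-periodic, let $\mathcal L=P-V$, and let $a$ be a $T$-periodic solution of $\mathcal La=0$. Suppose that $z$ is a polynomial in $t$ with smooth $T$-periodic coefficients, and that $\mathcal Lz$ is $T$-periodic. Since $[P,\chi]a=\mathcal L(\chi a)$,
$$\Omega\big(a,z(\cdot+T)-z\big)=\big\langle(\chi(\cdot-T)-\chi)a,\mathcal Lz\big\rangle=-\int_0^Ta\,\mathcal Lz. \tag{2.7}$$
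For $V=\Theta(\omega)$ we have $\mathcal L(t\cos\omega t)=\Theta'(\omega)\sin\omega t$. So (2.7) gives
$$\Omega(\phi',\phi)=\tfrac12A^2\omega\,\Theta'(\omega)>0\qquad\text{for }\phi=A\cos\omega(t-t_0),\ A\neq0. \tag{2.8}$$

### 2.3 The solution set

Let $\mathcal S$ be the set of nonnegative continuous solutions of (1.2), with the topology of local uniform convergence. Let $\mathcal S_+=\{v\in\mathcal S:\inf v>0\}$.

**Lemma 3.** *(a) Every $v\in\mathcal S$ satisfies $|v'|\le\alpha v\le C$, and $\mathcal S$ is compact in $C^1_{\rm loc}$.*

*(b) There is $\varepsilon_0>0$ such that any $v\in\mathcal S$ with $\mathcal H(v)\ge0$ and $\inf v<\varepsilon_0$ is zero or the profile of a bubble. The profiles of singular solutions are exactly the elements of $\mathcal S_+$.*

*Proof.* (a) For $\sigma\ge1$, (2.1) gives $K(t+s)\le e^{\alpha|s|}K(t)$, so $|v'|\le\alpha v$. For $\sigma<1$, apply (F1) and (F2) to $v(t)$ and $v(-t)$. It follows that $v(t)\ge v(t)^p\int K(s)e^{-\beta|s|}ds$, which bounds $v$. Finally, the functions $v'=K*(pv^{p-1}v')$ are equicontinuous.

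(b) Let $A^\pm(t)=\int_0^\infty e^{-\alpha r}v(t\pm r)^p\,dr$ and $A=A^++A^-$. By (a) and the bounds on $K$, we have $v\asymp A$, and $\mathcal H(v)\ge0$ implies $A^+A^-\le CA^{p+1}$. Since $A'=\alpha(A^+-A^-)$,
$$(A')^2\ge\alpha^2A^2(1-CA^{p-1}).$$
If $A$ is small at some point, it therefore decreases in one direction and is $O(e^{-\alpha|t|})$ there. Then $u$ or its Kelvin transform is bounded near $0$, and (F1) applies. For the last assertion, note that $\inf v=0$ forces $\mathcal H(v)=0$, because translates of $v$ then tend to $0$. ∎

Elements of $\mathcal S_+$ have bounded derivatives of all orders, since $K$ gains $2\sigma$ derivatives. For $v_1,v_2\in\mathcal S_+$, the difference $w=v_1-v_2$ solves $Pw=Vw$ with
$$V=p\int_0^1(\tau v_1+(1-\tau)v_2)^{p-1}d\tau .$$
For $v_1=v_2$ this is the potential of the linearized equation. With $F=v_1^p+v_2^p$, we have for some $p_0>1$
$$|V'|\le2\sigma V,\qquad |F'|\le\beta F,\qquad p_0F\le V\,(K*F)\le pF. \tag{2.9}$$
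The first two bounds follow from Lemma 3(a). The last holds because $V(K*F)/F=\tanh(px)/\tanh x$, where $x=\frac12\log(v_1/v_2)$ is bounded.

## 3. An oscillation estimate for $\sigma>2$

Here $m\ge2$, and all constants depend only on $n$ and $\sigma$. Put
$$\kappa=\frac{2n\alpha(\alpha+1)}{n+\alpha+2}.$$
Then
$$(p-1)\kappa=\frac{8\sigma(\alpha+1)(\alpha+\sigma)}{3\alpha+2\sigma+2}<4m(\alpha+m)=\nu^2-\alpha^2 .$$
Indeed, the left side increases with $\sigma$ for fixed $\alpha$. At $\sigma=m+1$ the inequality reads
$$(m-2)\alpha^2+(3m^2-2m-4)\alpha+2(m^3+m^2-2m-1)>0,$$
which holds for $m\ge2$. We can therefore fix $p<p_1<p_2<\Lambda$ and $\rho\in(\alpha,\nu)$ with
$$(\Lambda-1)\kappa<(\rho-\alpha)(\nu+\alpha). \tag{3.1}$$

Functions in this section are $\ell$-periodic on $\mathbb R$, and zeros and sign changes are counted per period. A *lobe* of a function is a component of the set where it is nonzero.

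**Lemma 4.** *Let $x\in C^2$, and suppose that $g=L_ix$ has finitely many zeros. Then $x$ has finitely many zeros, and no more sign changes than $g$. If the two numbers of sign changes are equal and positive, all zeros of $x$ are simple. If in addition $g$ changes sign at each of its zeros, each lobe of $x$ meets exactly one lobe of $g$ of the same sign, and this is an order-preserving bijection of lobes.*

*Proof.* If $x(t_0)=x'(t_0)=0$, then
$$x(t)=-\mu_i^{-1}\int_{t_0}^t\sinh(\mu_i(t-s))\,g(s)\,ds .$$
So $xg<0$ in a punctured neighbourhood of $t_0$. In particular all zeros of $x$ are isolated.

On each lobe of $x$, choose a maximum point of $|x|$. There $xg>0$. These points give $g$ at least as many sign changes as $x$, and a multiple zero of $x$ gives two more. In the last case of the lemma, each lobe of $g$ contains exactly one chosen point. Since a lobe of $x$ lies between the chosen points of its two neighbours, the last claim follows. ∎

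Let $\eta>0$ be a small constant, fixed below. Consider triples $(F,V,\tilde w)$ such that

- $F>0$ is Lipschitz and $|F'|\le\beta F$;
- $V>0$ is continuous and $V\,(K*F)\le p_2F$;
- $\tilde w\in C^1$ is not identically zero.

Put $x_m=V\tilde w$ and $h_m=F$. For $0\le k<m$ put $x_k=L_k^{-1}x_{k+1}$ and $h_k=L_k^{-1}h_{k+1}$. Finally put
$$y=x_0,\qquad h=h_0,\qquad w=q*y=K*(V\tilde w),\qquad \mathcal N=L_m^{-1}|y|>0 .$$
The triple is a *configuration* if
$$|\tilde w-w|+|\tilde w'-w'|\le\eta\,\mathcal N. \tag{3.2}$$
Exact solutions of $Pw=Vw$ correspond to $\tilde w=w$. Configurations carry the topology of $C^0\times C^0\times C^1$.

A configuration is *regular* if the following two conditions hold.

**(R1)** The function $\tilde w$ has exactly $2N\ge2$ zeros, all simple, and $y$ has at least $2N$ sign changes.

By Lemma 4, each $x_k$ with $k<m$ then has exactly $2N$ zeros, all simple. Number the lobes $I^k_j$ of $x_k$ consecutively, $j\in\mathbb Z$, so that $(-1)^jx_k>0$ on $I_j^k$ and $I^k_j$ meets $I^{k+1}_j$. Write
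$$I^0_j=(z_{j-1},z_j),\qquad a_j=\max_{I_j^0}|y|/h .$$
A point where this maximum is attained is a *centre* of $I^0_j$.

**(R2)** For each $j$, the lobe $I^m_j$ contains a centre of $I^0_j$, and $|x_m|\le\Lambda a_jF$ on $I^m_j$.

**Proposition 5.** *If $\eta$ is small, every regular configuration satisfies $|w|+|w'|\ge c\,\mathcal N$. For each $\ell$, the regular configurations form an open and closed subset of the configurations.*

*Proof.* **Step 1: the weight.** We have $|h'|\le\alpha h$ and $|h_2'|\le\beta h_2$. Since $r\mapsto e^{\beta r}h_2(t\pm r)$ is nondecreasing, the quantity $(\mu+\beta)\int_0^\infty e^{-\mu r}h_2(t\pm r)\,dr$ is nonincreasing in $\mu$. Therefore
$$\mu_1(\mu_1+\beta)h_1\le\alpha(\alpha+\beta)L_0^{-1}h_2=\alpha(\alpha+\beta)\big(h_1+(\mu_1^2-\alpha^2)h\big).$$
This rearranges to
$$h_1\le\kappa h. \tag{3.3}$$

**Step 2: a barrier.** Take a regular configuration, and choose any centre $t_j$ in each $I_j^0$. By (R2), Lemma 4 and the maximum principle, $|x_k|\le\Lambda a_jh_k$ on $I^k_j$, successively for $k=m,\dots,1$.

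The second derivative test gives $(-1)^jx_1(t_j)\ge a_jh_1(t_j)>0$, so $t_j\in I^1_j$. Hence $x_1$ changes sign exactly once between consecutive centres, and
$$(-1)^jL_0y\le\Lambda a_jh_1\quad\text{on }[t_{j-1},t_{j+1}]. \tag{3.4}$$

Fix $j$. Normalize so that $j$ is even, $a_j=1$ and $t_j=0$. Let $\psi$ solve $L_0\psi=0$ with the same value and derivative as $h$ at $0$. Then
$$\psi(t)-h(t)=\alpha^{-1}\int_0^t\sinh(\alpha(t-s))\,h_1(s)\,ds\ge0. \tag{3.5}$$
Since $(\psi'h-\psi h')'=\psi h_1>0$, the ratio $\psi/h$ increases on $(0,\infty)$.

The function $\underline y=h-(\Lambda-1)(\psi-h)$ solves $L_0\underline y=\Lambda h_1$ and has the same value and derivative as $y$ at $0$. By (3.4), $y\ge\underline y$ on $[0,t_{j+1}]$. As $\underline y/h$ decreases, $\underline y\le-a_{j+1}h$ beyond $t_{j+1}$. Thus $y\ge\underline y$ on $[0,z_{j+1}]$, and $\underline y<0$ afterwards.

For $\mu\ge\nu$ put $\theta_\mu=(\Lambda-1)\kappa/(\mu^2-\alpha^2)$. By (3.1), $\theta_\mu\le\theta:=\theta_\nu<1$. Taking the Laplace transform of (3.5) and using (3.3), we obtain
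$$\int_0^{z_{j+1}}e^{-\mu t}y\ \ge\ \int_0^\infty e^{-\mu t}\underline y\ \ge\ (1-\theta_\mu)\int_0^\infty e^{-\mu t}h. \tag{3.6}$$
Since $y\le h$ on $I^0_j$, this implies
$$\int_{I^0_{j+1}}e^{-\mu t}|y|\le\theta\int_{t_j}^{z_j}e^{-\mu t}|y|. \tag{3.7}$$
This inequality does not depend on the normalization, so it holds for every $j$.

Put $Z^\pm_\mu(t)=\int_0^\infty e^{-\mu r}y(t\pm r)\,dr$. For $t\in\{z_{j-1},t_j\}$, (3.7) shows that $Z^+_\mu(t)$ is an alternating series whose terms decrease by a factor at most $\theta$. Hence
$$Z_\mu^+(t)\ge(1-\theta)^2\int_0^\infty e^{-\mu r}|y(t+r)|\,dr,\qquad t\in\{z_{j-1},t_j\}. \tag{3.8}$$
The mirror statement holds for $Z^-_\mu$ at $t_j$ and $z_j$. For odd lobes the signs are reversed. The same alternating series, (3.6) and $|h'|\le\alpha h$ give
$$\frac{1-\theta_\mu}{\mu+\alpha}\,h(t_j)\le Z^\pm_\mu(t_j)\le\frac{h(t_j)}{\mu-\alpha}. \tag{3.9}$$

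For $i\ge m$ let $w_i=L_i^{-1}y=(Z^+_{\mu_i}+Z^-_{\mu_i})/(2\mu_i)$, so that $w=\sum r_iw_i$. For every $j$ we have shown
$$(-1)^jw_i(t_j)>0,\qquad(-1)^jw_m(t_j)\ge(1-\theta)^2\mathcal N(t_j),\qquad(-1)^jy(t_j)\ge c\,\mathcal N(t_j). \tag{3.10}$$

**Step 3: transversality.** Keep the normalization. The function $e^{-\alpha t}(y'+\alpha y)$ is nonnegative at $z_{j-1}$ and at $t_j$. Its derivative $-e^{-\alpha t}x_1$ can change sign between these points only from positive to negative. So $y'+\alpha y\ge0$ on $[z_{j-1},t_j]$.

For $i\ge m$ and $\mu=\mu_i$, put
$$Y_i=w_i'+\rho w_i=\frac{(\mu+\rho)Z^+_\mu-(\mu-\rho)Z^-_\mu}{2\mu}.$$
Then $L_iY_i=y'+\rho y\ge(\rho-\alpha)|y|$ on $[z_{j-1},t_j]$.

At $z_{j-1}$, (3.8) and its mirror statement give $Y_i>0$ and $Y_m\ge c\,\mathcal N$. At $t_j$, (3.9) gives
$$2\mu Y_i\ge\frac{h(t_j)}{\mu^2-\alpha^2}\Big[2\mu(\rho-\alpha)-(\Lambda-1)\kappa\,\frac{\mu+\rho}{\mu+\alpha}\Big].$$
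This is positive by (3.1), because $\mu+\rho\le2\mu$ and $\mu+\alpha\ge\nu+\alpha$. By (3.10), it also gives $Y_m(t_j)\ge c\,\mathcal N(t_j)$.

Since $L_m\mathcal N=|y|$, the maximum principle yields $Y_i\ge0$ and $Y_m\ge c\,\mathcal N$ on $[z_{j-1},t_j]$. Summing, $w'+\rho w\ge c\,\mathcal N$ there. Symmetrically, $-w'+\rho w\ge c\,\mathcal N$ on $[t_j,z_j]$. This proves $|w|+|w'|\ge c\,\mathcal N$ everywhere. For small $\eta$, (3.2) and (3.10) then give
$$|\tilde w|+|\tilde w'|\ge c\,\mathcal N,\qquad(-1)^j\tilde w(t_j)\ge c\,\mathcal N(t_j). \tag{3.11}$$

**Step 4: (R2) improves itself.** The centres were chosen arbitrarily, and $\tilde w$ has only $2N$ zeros. So by (3.11), all centres of $I_j^0$ lie in one lobe of $\tilde w$. By (R2) this lobe is $I^m_j$, and it lies in $(t_{j-1},t_{j+1})$.

Let $\eta'=\eta/r_m<(1-\theta)^2$. For even $j$,
$$\tilde w\le r_mL_m^{-1}(y+\eta'|y|)+\sum_{i>m}r_iL_i^{-1}y .$$
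By (3.10), each term on the right is nonpositive at $t_{j\pm1}$. Between these points, $y\le y+\eta'|y|\le(1+\eta')a_jh$. The maximum principle, applied to each term, gives $\tilde w\le(1+\eta')a_j\,q*h=(1+\eta')a_j\,K*F$ there. Odd $j$ is the same with signs reversed. Hence
$$|x_m|\le(1+\eta')p_2\,a_jF\quad\text{on }I^m_j .$$
We fix $\eta$ so small that also $(1+\eta')p_2<\Lambda$.

**Step 5: conclusion.** Near a configuration satisfying (R1), the zeros of $\tilde w,x_0,\dots,x_{m-1}$ stay simple and move continuously, and the numbering of lobes persists. By Step 4, (R2) holds with a strict margin and for all centres. So regularity is an open condition.

If regular configurations converge to a configuration, then (3.10) and (3.11) pass to the limit and give (R1). The lobes then converge, and (R2) passes to the limit as well. ∎

## 4. Zeros are simple when $\sigma>2$

**Theorem 6.** *Let $\sigma>2$. Let $V$ be smooth with bounded derivatives, and let $F$ lie between two positive constants. Assume that $|F'|\le\beta F$ and $p_0F\le V(K*F)\le pF$ for some $p_0>1$. Then there is $\delta>0$ such that every nonzero solution $w\in X_\delta^0$ of $Pw=Vw$ has only simple zeros.*

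Note that $V$ lies between two positive constants. Constants in this section may depend on $V$ and $F$. Fix $\nu<\gamma<\gamma'<\beta$. Call a symmetric $C^1$ kernel $D$ *$\varepsilon$-small* if
$$|D(t,s)|+|\partial_tD(t,s)|\le\varepsilon e^{-\gamma|t-s|}.$$
We also write $D$ for the integral operator. We first make $w$ decay, at the cost of a small *symmetric* perturbation.

**Lemma 7.** *Let $\delta$ be small, and let $0\ne w\in X^0_\delta$ solve $Pw=Vw$. Then $U=w/\cosh(2\delta t)$ is $O(e^{-\delta|t|})$, and $PU=(V+VDV)U$ for some $C\delta$-small kernel $D$.*

*Proof.* By (2.2), all derivatives of $w$ are $O(e^{\delta|t|})$. The equation for $w$ becomes $PU=V(U+f)$, where
$$f=\frac1V\sum_\pm\frac{e^{\pm2\delta t}}{2\cosh2\delta t}\big(P(\partial)-P(\partial\pm2\delta)\big)U .$$
Put $g=VU$. By (2.2) and absorption,
$$\|f\|_{X^2_{\gamma'}}\le C\delta\|U\|_{X_{\gamma'}^{2+2\sigma}}\le C\delta\|g\|_{X^{-2}_{\gamma'}},$$
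and the same holds for all translates.

For $l\in\mathbb Z$, let $b_l$ be the maximum of $\langle g,\varphi\rangle$ over the unit ball of $H_0^2(l-1,l+1)$, attained at $\varphi_l$. Write $f=\sum f_k$ using a periodic smooth partition of unity, with $f_k$ supported in $(k-1,k+1)$. Let $l=l(k)$ maximize $e^{-\gamma|k-l|}b_l$. Then $b_l>0$ and $b_k\le b_l$. Since $\gamma<\gamma'$, the last display gives
$$\|f_k\|_{H^2}\le C\delta e^{-\gamma|k-l|}b_l,\qquad|\langle f_k,g\rangle|\le C\delta e^{-\gamma|k-l|}b_l^2 .$$
The symmetric operator
$$D_k=\frac{f_k\otimes\varphi_l+\varphi_l\otimes f_k}{b_l}-\frac{\langle f_k,g\rangle}{b_l^2}\,\varphi_l\otimes\varphi_l$$
maps $g$ to $f_k$. Since $H^2\subset C^1$, the sum $D=\sum D_k$ is $C\delta$-small, and $Dg=f$. ∎

Next we pass to a circle of length $\ell\gg R\gg1$. Let $F_\ell$ be the $\ell$-periodic function obtained from $F|_{[-\ell/4,\ell/4]}$ by reflections. Fix a constant $0<V_0\le\inf V$ with $8V_0\sup F\le\Theta(0)\inf F$. Let $V_\ell$ be continuous and $\ell$-periodic, with

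- $V_\ell=V$ on $[-R,R]$;
- $V_0\le V_\ell\le V$ on $J_R=[-R-1,R+1]$;
- $V_\ell=V_0$ on the rest of the period.

For large $\ell$ we have $V_\ell\,(K*F_\ell)\le p_1F_\ell$. Let $D$ be $\varepsilon$-small and supported in $[-R,R]^2$. On $L^2(\mathbb R/\ell\mathbb Z)$, the operator $W=V_\ell+V_\ell DV_\ell$ satisfies
$$(1-C\varepsilon)V_\ell\le W\le(1+C\varepsilon)V_\ell. \tag{4.1}$$
Let $0<\lambda_0\le\lambda_1\le\cdots$ be the eigenvalues of $P\phi=\lambda W\phi$.

**Lemma 8.** *Let $\varepsilon$ be small, $R$ large, and $\ell$ large depending on $R$. Then at most $CR$ eigenvalues are $\le2$. For each bounded interval $J$, every eigenfunction with $|\lambda-1|\le\varepsilon$ satisfies*
$$\|\phi\|_{C^2(J)}\le C_J\big(|\phi(0)|+|\phi'(0)|\big). \tag{4.2}$$
*The constants do not depend on $R$, $\ell$ or $D$.*

*Proof.* We have $P-2W\ge\frac12P-C1_{J_R}$. As $K$ is bounded, $1_{J_R}P^{-1}1_{J_R}$ has trace $O(R)$. This gives the eigenvalue count.

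The numbers $1/\lambda_k$ are the min-max values of $\langle g,K*g\rangle/\langle g,W^{-1}g\rangle$. Testing with $g=F1_{[-R,R]}$ gives $\lambda_0\le(1+C\varepsilon+C/R)/p_0<1-\varepsilon$. So an eigenvalue $\lambda_k$ with $|\lambda_k-1|\le\varepsilon$ has $1\le k\le CR$.

Keep $k$ fixed and deform the problem in three stages.

1. Scale $D$ to $0$. By (4.1), $\lambda_k\le1+C\varepsilon$ throughout.
2. Increase the potential linearly to $p_1F_\ell/(K*F_\ell)$. Then $\lambda_k$ does not increase.
3. Deform $F_\ell$ linearly to $1$ through weights $\hat F$, with potential $\hat V=p_1\hat F/(K*\hat F)$.

In the third stage $\lambda_k\le1$. To see this, take $k+1$ disjoint arcs $A_i$ of a large fixed length, which is possible for large $\ell$. For $g=\sum c_i\hat F1_{A_i}$,
$$\langle g,K*g\rangle\ge\sum c_i^2\Big(\int_{A_i}\hat F\,(K*\hat F)-C\Big)\ge\frac1{p_1}\sum c_i^2\int_{A_i}\hat F\,(K*\hat F)=\int\frac{g^2}{\hat V}.$$

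At any time of the deformation, with data $(\hat F,\hat V,\hat D)$, a $k$-th eigenfunction $\phi$ defines the triple $(\hat F,\lambda_k\hat V,\phi+\hat D\hat V\phi)$, for which $w=\phi$. For small $\varepsilon$ this is a configuration. Indeed $(1+C\varepsilon)p_1\le p_2$, and (3.2) follows from
$$e^{-\gamma|\cdot|}*|\phi|\le e^{-\gamma|\cdot|}*q*|y|\le C\mathcal N. \tag{4.3}$$

Consider the set of pairs consisting of a time and a normalized $k$-th eigenfunction, taken up to sign. It is compact. It maps onto the time interval with connected fibres, namely projective spaces, so it is connected. At the final time the coefficients are constant. Since $\Theta$ is strictly increasing and $k\ge1$, the eigenfunctions are then nonconstant sinusoids, and these satisfy (R1) and (R2). By Proposition 5, all the configurations are regular.

In particular, $\mathcal N(0)\le C(|\phi(0)|+|\phi'(0)|)$ at the initial time. There $|P\phi|\le C(|\phi|+\mathcal N)$ and $\mathcal N(t)\le e^{\nu|t|}\mathcal N(0)$. So (2.2) and (4.3) give $\|\phi\|_{X_\gamma^{2\sigma}}\le C\mathcal N(0)$. Since $2\sigma>4$, (4.2) follows. ∎

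*Proof of Theorem 6.* Fix $\varepsilon$ as in Lemma 8. Take $\delta$ so small that the kernel $D$ of Lemma 7 is $\varepsilon/2$-small. These choices are unaffected by translations. Suppose that $w\ne0$ and $w(0)=w'(0)=0$. Then $U(0)=U'(0)=0$. Fix a bounded open interval $J\ni0$ on which $U\not\equiv0$.

Mollify the functionals $\phi\mapsto\phi(0)$ and $\phi\mapsto\phi'(0)$, and correct them by small multiples of a test function not orthogonal to $U$. This gives $\zeta_1,\zeta_2\in C_c^\infty(J)$ with $\langle\zeta_i,U\rangle=0$, as close as we like to these functionals in $C^2(J)^*$. We choose them so close that (4.2) implies
$$\|\phi\|_{L^2(J)}^2\le C\sum_i\langle\zeta_i,\phi\rangle^2. \tag{4.4}$$

Let $\chi_R$ be a cutoff supported in $[-R,R]$ and equal to $1$ on $[-R/2,R/2]$, with $|\chi_R'|\le C/R$. For a small fixed $\tau_0$ and $0\le\tau\le\tau_0$, the kernel
$$\chi_RD\chi_R+\tau\sum_i(\zeta_i/V)\otimes(\zeta_i/V)$$
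is $\varepsilon$-small. Its operator on the circle is $W_\tau=W_0+\tau\sum\zeta_i\otimes\zeta_i$.

By analytic perturbation theory, we can choose analytic eigenvalues $\lambda_k(\tau)$ and $W_\tau$-orthonormal eigenfunctions $\phi_k(\tau)$. They satisfy
$$-\lambda_k'=\lambda_k\sum_i\langle\zeta_i,\phi_k\rangle^2 .$$
Each branch is monotone, and by Lemma 8 at most $CR$ of them meet the window $|\lambda-1|\le R^{-2}$. Integrating in $\tau$ and using (4.4), we find a value of $\tau$ with
$$\sum_{|\lambda_k-1|\le R^{-2}}\|\phi_k\|^2_{L^2(J)}\le C/R. \tag{4.5}$$

The periodization $U_\ell$ of $U$ is bounded in $L^2$. By Lemma 7 and the choice of $\zeta_i$, it satisfies $\|(P-W_\tau)U_\ell\|_{L^2}\le Ce^{-\delta R/2}$. So $U_\ell$ is within $CR^2e^{-\delta R/2}$ of its spectral projection onto the window. By (4.5) and Cauchy–Schwarz, that projection has $L^2(J)$ norm $O(R^{-1/2})$. Letting $R\to\infty$ gives $U=0$ on $J$, a contradiction. ∎

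## 5. The range $\sigma\le2$

**Lemma 9.** *For $0<\sigma\le2$ there are $c>0$ and $\gamma$ with $\alpha<\gamma<\min(\alpha+2,\beta)$ such that*
$$S(\xi):=-\operatorname{Re}\big[(\sigma+i\xi)P(i\xi-\gamma)\big]\ge c\qquad\text{for all }\xi\in\mathbb R .$$

*Proof.* Let $\sigma<2$ and take $\gamma=n/2$. The function $S$ is even. Write $\xi=2y\ge0$, $a=\pi\sigma/2$ and $b=\tanh\pi y$. The reflection formula gives
$$S=\frac{2^{2\sigma+1}}\pi\big|\Gamma(1+\tfrac\sigma2+iy)\big|^2\left|\frac{\Gamma(\frac{n+\sigma}2+iy)}{\Gamma(\frac{n-\sigma}2+iy)}\right|\cosh(\pi y)\,\big(\sin a\cos\vartheta-b\cos a\sin\vartheta\big),$$
where the argument of the quotient of Gamma functions is
$$\vartheta=\int_{(n-\sigma)/2}^{(n+\sigma)/2}\ \sum_{k\ge0}\frac y{(x+k)^2+y^2}\,dx .$$
Clearly $S(0)>0$. The sum decreases in $x$ and equals $\pi b/2$ at $x=\frac12$. As $(n-\sigma)/2>\frac12$, we get $0<\vartheta<ab<\pi$ for $y>0$. Since $x^{-1}\cot x$ decreases on $(0,\pi)$,
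$$\cot\vartheta>\cot(ab)\ge b\cot a .$$
So $S>0$. As $y\to\infty$, $\vartheta=a-\frac{\sigma(n-1)}{2y}+O(y^{-2})$, and hence $S\asymp y^{2\sigma}$.

For $\sigma=2$, $S$ is a quadratic polynomial in $\xi^2$. At $\gamma=\alpha+2$ it equals $(2n-2)\xi^2(\xi^2+4)$. For slightly smaller $\gamma$ its constant term $-2P(\gamma)$ is positive, and so are its other coefficients. ∎

Fix this $\gamma$ and some $\gamma'\in(\gamma,\beta)$. In this section $\|\cdot\|$ is the norm of $X^{1+2\sigma}_{\gamma'}$.

**Proposition 10.** *Let $\sigma\le2$, $0\le V\le M$ and $|V'|\le2\sigma V$. The space $\mathcal K(V)=\{w\in X_\gamma^{1+2\sigma}:Pw=Vw\}$ has dimension two, and $\Omega$ is nondegenerate on it.*

*Suppose that such potentials $V_k$ converge to $V$ in $C^1_{\rm loc}$, and that $w_k\in\mathcal K(V_k)$ satisfy $\|w_k\|=1$. Then a subsequence of $w_k$ converges in $\|\cdot\|$ to an element of $\mathcal K(V)$.*

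*Proof.* Let $z\in H^{1+2\sigma}$ and $g=(P(\partial-\gamma)-V)z$. By Plancherel's theorem and Lemma 9,
$$-\langle g,\sigma z-z'\rangle\ge c\|z\|_{L^2}^2+\int(\sigma V+\tfrac12V')z^2\ge c\|z\|_{L^2}^2 .$$
So $\|z\|_{L^2}\le C\|g\|_{H^1}$, and ellipticity gives $\|z\|_{H^{1+2\sigma}}\le C_M\|g\|_{H^1}$. Apply the method of continuity along $\tau V$, $0\le\tau\le1$, and the symmetry $t\mapsto-t$. It follows that $\mathcal L=P-V$ has inverses
$$G_\pm:e^{\pm\gamma t}H^1\to e^{\pm\gamma t}H^{1+2\sigma},$$
bounded in terms of $M$.

By (2.3), $\Pi=(G_+-G_-)[P,\chi]$ maps $X^{1+2\sigma}_{\gamma'}$ boundedly into $\mathcal K(V)$. For $w\in\mathcal K(V)$ we have $\mathcal L(\chi w)=[P,\chi]w=-\mathcal L((1-\chi)w)$, so $\Pi w=w$. Thus $\Pi$ is a projection onto $\mathcal K(V)$.

It varies continuously along $\tau V$, so its rank is the rank for $V=0$. That rank is two by the residue theorem, because the only zeros of $P(\lambda)$ with $|\operatorname{Re}\lambda|\le\gamma$ are the simple zeros $\pm\alpha$.

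The operators $G_+$ and $G_-$ are adjoint to each other. Hence for $w\in\mathcal K(V)$ and $\zeta\in C_c^\infty$,
$$\langle w,\zeta\rangle=-\Omega\big(w,(G_+-G_-)\zeta\big).$$
Since $(G_+-G_-)\zeta\in\mathcal K(V)$, the form $\Omega$ is nondegenerate.

Finally, $w_k=\Pi_kw_k$ is bounded in $X_\gamma^{1+2\sigma}$. A subsequence converges in $X^1_{\gamma'}$, and then in $\|\cdot\|$ by (2.2). ∎

**Corollary 11.** *Let $\sigma\le2$. Then $v_c$ is a strict local minimum of $\mathcal H$ on $\mathcal S_+$. Each $v\in\mathcal S_+$ has a neighbourhood in $\mathcal S_+$ in which solutions of equal energy are translates of each other. Every $v\in\mathcal S_+$ is periodic.*

*Proof.* By (2.9), Proposition 10 applies to differences of solutions. By (2.2), convergence in $\mathcal S_+$ implies convergence in $\|\cdot\|$. We pass to subsequences freely.

Let $v_k\to v_c$ with $v_k\ne v_c$. The normalized differences $(v_k-v_c)/\|v_k-v_c\|$ converge to a nonzero sinusoid of frequency $\omega$. By (2.5), (2.6) and (2.8), $\mathcal H(v_k)>E_c$ for large $k$.

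Next suppose that $v_k,\tilde v_k\to v_c$ have equal energies and are not translates. Put $\zeta=1_{[0,2\pi/\omega]}\sin\omega t$. After bounded translations, $v_k-v_c$ and $\tilde v_k-v_c$ are orthogonal to $\zeta$, and their normalized limits are positive multiples of $\cos\omega t$. The normalized limit $\psi$ of $w_k=\tilde v_k-v_k$ is then a nonzero multiple of $\cos\omega t$.

Apply (2.5) with $U=v_k$, and divide by $\|w_k\|(\|v_k-v_c\|+\|\tilde v_k-v_c\|)$. In the limit, (2.6) gives $\Omega(\phi',\psi)=0$ for a positive multiple $\phi$ of $\cos\omega t$. This contradicts (2.8).

Now let $v$ be nonconstant, and let $v_k,\tilde v_k\to v$ have equal energies. Choose $\zeta\in C_c^\infty$ with $\langle\zeta,v'\rangle\ne0$. After translations tending to $0$, we have $\langle\zeta,\tilde v_k-v_k\rangle=0$. If $\tilde v_k\ne v_k$, the normalized differences converge to some $\psi\ne0$ in $\mathcal K(pv^{p-1})$ with $\langle\zeta,\psi\rangle=0$. By (2.5), $\Omega(v',\psi)=0$, so $\psi$ is a multiple of $v'$. This is a contradiction. Hence $\tilde v_k=v_k$ for large $k$.

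Finally, let $v\in\mathcal S_+$ be nonconstant, and let $v(\cdot+t_k)\to v_\infty$ with $t_k\to\infty$. By the first assertion, $v_\infty\ne v_c$. By the previous paragraph, $v(\cdot+t_k+o(1))=v_\infty$ for all large $k$. So $v$ is periodic. ∎

## 6. Proof of Theorem 1

Let $\sigma\in(0,n/2)$ be arbitrary. For $v\in\mathcal S_+$, let $\mathcal J(v)$ be the space of solutions $\phi\in X_\delta^0$ of $P\phi=pv^{p-1}\phi$. By Theorem 6 or Proposition 10, for small $\delta<\min(1,\alpha)$,
$$\dim\mathcal J(v)\le2 .$$
In particular, $\mathcal J(v_c)$ is spanned by $\cos\omega t$ and $\sin\omega t$.

**Lemma 12.** *Let $v\in\mathcal S_+$ be nonconstant and $T$-periodic. Then $\dim\mathcal J(v)=2$, and $\Omega$ is nondegenerate on $\mathcal J(v)$. Moreover, $v$ lies on a $C^1$ curve of periodic solutions parametrized by $\mathcal H$. If $v$ is even, so are these solutions.*

*Proof.* Let $\mathcal J_0\subset\mathcal J(v)$ consist of the solutions that are polynomials in $t$ with $T$-periodic coefficients. It contains $v'$. Suppose that $\Omega$ vanishes on $\mathcal J_0$.

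Given $b\in\mathcal J_0$ of degree $d$, choose $z$ of degree $d+1$ with $z(\cdot+T)-z=b$. Then $\mathcal Lz$ is periodic, and by (2.7) it is orthogonal to all periodic solutions. By the Fredholm alternative, subtracting a periodic function from $z$ gives a solution of degree $d+1$. Iterating contradicts $\dim\mathcal J(v)\le2$. So $\Omega\not\equiv0$ on $\mathcal J(v)$. As $\Omega$ is antisymmetric, the first assertion follows.

Put $z_0=v(T\,\cdot)$ and $K_S(t)=SK(St)$. Near $(z_0,T,0)$ in $C^2(\mathbb R/\mathbb Z)\times\mathbb R^2$, consider the map
$$(z,S,\lambda)\mapsto\big(z-K_S*z^p+\lambda z_0',\ \langle z,z_0'\rangle,\ \mathcal E(z,S)\big).$$
Here $\mathcal E(z,S)$ is the right side of (1.3) for the function $z(\cdot/S)$, integrated against $\chi'(t)\,dt$. By the bounds on $K'$ and $K''$, this map is $C^1$. Its derivative is Fredholm of index zero.

Let $(\dot z,\dot S,\dot\lambda)$ lie in the kernel of the derivative. Pairing the first component with $(z_0^p)'$ gives $\dot\lambda=0$. So
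$$\phi=\dot z(t/T)-(\dot S/T)\,t\,v'\in\mathcal J(v).$$
By the polarized form of (2.4), the third component gives $\Omega(v',\phi)=0$. So $\phi$ is a multiple of $v'$. Then $\dot S=0$, and the second component gives $\dot z=0$.

The inverse function theorem now gives a locally unique preimage of $(0,0,E)$ for $E$ near $\mathcal H(v)$. Pairing its first component with $(z^p)'$ shows that $\lambda=0$. If $z_0$ is even, uniqueness shows that $z$ is even. ∎

Since $\Theta$ is strictly increasing and $\Theta'(\omega)\ne0$, bifurcation from a simple eigenvalue [CR] applies to $z=K_S*z^p$ in the even $C^2$ functions. It gives solutions
$$z=v_c+\epsilon\cos2\pi t+o_{C^2}(\epsilon),\qquad S\to2\pi/\omega\qquad(\epsilon\to0). \tag{6.1}$$

**Classification for $\sigma>2$.** By (2.9) and Theorem 6, two elements of $\mathcal S_+$ with the same value and derivative at one point coincide. So each $v\in\mathcal S_+$ is symmetric about each of its critical points, and it is periodic if it has two of them.

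Otherwise $v$ is eventually monotone, and $(v,v')\to(v_c,0)$ as $t\to\infty$. Its phase curve then meets one of the small closed curves around $(v_c,0)$ given by (6.1). So $v$ is a translate of that periodic solution, which is absurd.

Hence every $v\in\mathcal S_+$ is periodic, and is determined up to translation by $a=\min v$. By (1.2), $a\le v_c$, with equality only for $v=v_c$.

The set of minima that occur in $(0,v_c)$ is nonempty by (6.1) and closed by compactness. It is also open: along a curve from Lemma 12 the energies are distinct, so the minimum is continuous and injective. Thus every $a\in(0,v_c)$ occurs.

The energy is a continuous and locally injective function of $a$. It tends to $0$ as $a\to0$, and to $E_c$ as $a\to v_c$. So it maps $(0,v_c)$ bijectively onto $(E_c,0)$.

**Classification for $\sigma\le2$.** By Corollary 11 and Lemma 12, each nonconstant translation orbit in $\mathcal S_+$ lies on a locally unique branch of orbits parametrized by the energy. Extend it to a maximal interval $(E_-,E_+)$, which is bounded by Lemma 3(a).

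Let $E$ tend to an endpoint, and place the minimum of each solution at $0$. A subsequential limit cannot be a nonconstant element of $\mathcal S_+$, since the branch would then extend. So the limit is $v_c$ or $0$.

- If it is $v_c$, the endpoint is $E_c$ and is approached from above, by Corollary 11.
- If it is $0$, the endpoint is $0$ and is approached from below, by Lemma 3(b).

So every maximal branch is defined on $(E_c,0)$ and tends to $v_c$ as $E\downarrow E_c$. By Corollary 11, any two branches agree near $E_c$, and hence everywhere. One branch exists by (6.1).

**The shape of $v_E$.** Consider the set of $E\in(E_c,0)$ for which some translate of $v_E$ is even, $T$-periodic for some $T$, and nonincreasing on $[0,T/2]$. It is nonempty by (6.1). It is closed by compactness, as the periods are locally bounded by Lemma 12.

For such a solution, $v'=K*(pv^{p-1}v')$, and $pv^{p-1}v'$ is odd, periodic and nonpositive on $[0,T/2]$. Apply the maximum principle and Hopf's lemma on $[0,T/2]$ to each operator in (2.1). This gives $v'\le-c\sin(2\pi t/T)$ on $[0,T/2]$.

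This inequality persists along the even curve of Lemma 12. So the set is open, and it is all of $(E_c,0)$. Together with (F1) and Lemma 3(b), this proves (a).

**Nondegeneracy.** Radial solutions are covered by Lemma 12 and the description of $\mathcal J(v_c)$. For $E>E_c$, the fields $v_E'$ and $\partial_Ev_E$ are independent because $\Omega(v_E',\partial_Ev_E)=1$.

We exclude nonradial solutions by comparison with the translation fields, as in [K]. Let $v$ be the profile and $V=pv^{p-1}$. Let $\varphi^{o}$ be the odd part of $\varphi$ with respect to a hyperplane through $0$, say $x_1=0$, and put
$$M(t)=e^{-\alpha t}\int_{\theta_1>0}|\varphi^o(e^{-t}\theta)|\,\theta_1\,d\theta .$$
The Riesz kernel minus its reflection is positive on the half-space. Hence $M\le K_1*(VM)$, where
$$K_1(t)=c_{n,\sigma}\int_{S^{n-1}}\theta_1(2\cosh t-2\theta_1)^{-\alpha}d\theta>0 .$$
This kernel is $O(e^{-(\alpha+1)|t|})$ at infinity.

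Differentiating (1.1) in $x_1$, for $u$ and for its Kelvin transform, shows that $\psi_\pm=e^{\pm t}(\alpha v\pm v')$ solve $\psi=K_1*(V\psi)$. They are nonnegative and nonzero, hence positive. By periodicity, $\psi=\psi_++\psi_-\ge c\cosh t$.

So $M/\psi\to0$ at infinity. At a positive maximum of $M/\psi$, the inequality $M\le K_1*(VM)$ would force $M/\psi$ to be constant. Hence $M=0$ for every hyperplane, and $\varphi$ is radial. This proves (b). ∎

## 7. Proof of Theorem 2

Let $\bar v(t)=e^{-\alpha t}\bar u(e^{-t})$. By (F3) and the hypothesis, it lies between two positive constants for $t\ge1$. Let $f=\bar v^p$ for $t\ge1$, extended as a constant for $t<1$, and let $v=K*f$. Fix $0<\delta_0<\min(1,\alpha)$. Averaging (1.4) over spheres and using (F3) gives, as $t\to\infty$,
$$v=\bar v+O(e^{-\delta_0t}),\qquad f=v^p+O(e^{-\delta_0t}). \tag{7.1}$$
Replacing $(f,v)$ by $(v^p,K*v^p)$ preserves (7.1) and gains regularity. After finitely many such steps, $f'$ is bounded.

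By (2.4), the function $v^{p+1}/(p+1)+I_f$ has derivative $(v^p-f)v'=O(e^{-\delta_0t})$. So for some $E$,
$$\widetilde{\mathcal H}(v(\cdot+j))=E+O(e^{-\delta_0j})\qquad(j\to\infty). \tag{7.2}$$
Every limit of translates of $v$ at $+\infty$ lies in $\mathcal S_+$ and has energy $E$. By Theorem 1, it is a translate of $v_E$.

Let $T$ be a period of $v_E$. For $j\in\mathbb Z$, let $U_j$ be a translate of $v_E$ closest to $v$ in $L^\infty(j,j+T+1)$, and let $d_j$ be the distance. Then $d_j\to0$ as $j\to\infty$. Consecutive intervals overlap in a full period, so
$$\|U_{j+1}-U_j\|_{L^\infty(\mathbb R)}\le d_j+d_{j+1}. \tag{7.3}$$

Take $\delta\le\delta_0/2$ smaller than the exponent used to define $\mathcal J(v_E)$. We claim that $d_j=O(e^{-\delta j})$.

Suppose instead that $d_ke^{\delta k}\to\infty$ along a sequence. Let $j=j(k)$ maximize $d_je^{-\delta|j-k|}$. Then $d_je^{\delta j}\to\infty$, so $j\to\infty$. Also $d_{j+i}\le e^{\delta|i|}d_j$ for all $i$. By (7.3), the functions
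$$w_j=d_j^{-1}(v-U_j)(\cdot+j)$$
satisfy $|w_j|\le Ce^{\delta|t|}$.

Pass to a subsequence with $U_j(\cdot+j)\to U$. By (7.1),
$$w_j=K*\big(V_jw_j+o(1)e^{\delta|t|}\big),$$
where the $V_j$ are bounded and converge locally uniformly to $pU^{p-1}$. So a subsequence of $w_j$ converges locally uniformly to some $\phi\in\mathcal J(U)$. By the choice of $U_j$, the distance from $\phi$ to $\mathbb RU'$ in $L^\infty(0,T+1)$ is $1$.

Now apply (2.5) at $U_j(\cdot+j)$ with $w=d_jw_j$. By (7.2), the left side is $o(d_j^2)$. By (2.4) and dominated convergence, $B(w_j,w_j)\to B(\phi,\phi)$.

- If $E>E_c$, dividing by $d_j$ gives $\Omega(U',\phi)=0$. By Lemma 12, $\phi\in\mathbb RU'$, a contradiction.
- If $E=E_c$, the linear term in (2.5) vanishes. Dividing by $d_j^2$ and using (2.6) gives $\Omega(\phi',\phi)=0$, which contradicts (2.8).

This proves the claim. By (7.3), $U_j$ converges uniformly, at rate $e^{-\delta j}$, to a translate $v_E(\cdot+\tau)$. Hence $v=v_E(\cdot+\tau)+O(e^{-\delta t})$. Together with (7.1) and (F3), this gives $u=u_{E,\tau}(1+O(|x|^\delta))$. ∎
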